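# The Complexity of Learning Oblique Trees and Maxout Networks with Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oblique decision trees, additive ensembles of such trees, and one-hidden-layer maxout networks are basic models of piecewise-linear prediction. We ask how long it takes to learn them from random examples and exact value queries, with arbitrary weights. Known polynomial-time algorithms need convexity, separation between the pieces, or axis-parallel structure, or are specific to ReLU units. We give one algorithm that learns all three models of size $n$ in time $n^{O(\log n)}$. It works under every distribution on bounded-precision points that avoids the discontinuities of the target. We also prove that ensembles and maxout networks require time $n^{\Omega(\log n)}$, assuming that Learning With Errors is quasi-polynomially hard. Under this assumption, the complexity of learning these two classes is therefore $n^{\Theta(\log n)}$.

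## 1 Introduction

Many predictors cut the input space into polyhedra and apply a simple rule on each. An *oblique decision tree* branches on linear inequalities, an *additive ensemble* sums several such trees, and a *maxout network* sums maxima of affine functions. Learning these models with queries is a classical problem, and it also underlies model extraction (Tramèr et al., 2016).

Queries are known to help in special cases. Baum (1990) and Kwek and Pitt (1998) learn a single polyhedron in polynomial time. Bshouty (1995) does the same for decision trees over Boolean variables. Chen, Klivans and Meka (2021) learn one-hidden-layer ReLU networks under Gaussian inputs.

These results leave open the case of many adjacent pieces bounded by arbitrary hyperplanes. Even for one oblique tree, the distribution-free bounds that we know of are exponential in a power of the dimension or in the number of hyperplanes.

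In this paper, we learn any signed sum of $s$ polyhedral pieces, defined by $k$ hyperplanes, in time $k^{O(\log s)}$ times a polynomial in the other parameters (Theorem 1). This covers all three models, with no assumption of margin, separation, or general position on the hyperplanes. We then show that the exponent is optimal for ensembles and maxout networks, under a standard lattice assumption (Theorem 2).

The lower bound does not apply to a single tree. Whether one oblique tree can be learned in polynomial time remains open.

## 2 Preliminaries

Let $\mathcal A$ be a finite set of hyperplanes in $\mathbb R^d$. We use the following terms.

- A point is *generic* if it lies on no hyperplane of $\mathcal A$.
- A *cell* is a connected component of the set of generic points.
- A *region* is an intersection of open halfspaces bounded by hyperplanes of $\mathcal A$. The whole space is a region.
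- A segment is *clean* if its endpoints are generic and none of its points lies on two hyperplanes of $\mathcal A$.

A function $f:\mathbb R^d\to\mathbb R$ is an *$(s,k)$-polyhedral sum* if there are a set $\mathcal A$ of at most $k$ hyperplanes, regions $C_1,\dots,C_s$, and affine functions $\ell_1,\dots,\ell_s$ such that

$$f(x)=\sum_{i=1}^s \ell_i(x)\,\mathbb 1[x\in C_i]\qquad\text{for every generic }x.$$

The regions may overlap, and their contributions may cancel.

An oblique tree with $s$ leaves is an $(s,s)$-polyhedral sum, and so is an additive ensemble with $s$ leaves in total. The leaves may carry constants or affine functions. A maxout network $\sum_u c_u\max_j \ell_{u,j}(x)$ with $s$ affine functions in total is an $(s,s^2)$-polyhedral sum: take one term for the region where each $\ell_{u,j}$ is the largest in its unit.

**On the representation of numbers.** A rational vector has *size* at most $B$ if it equals $p/q$, where the integer vector $p$ and the positive integer $q$ have entries bounded by $2^B$ in absolute value. A hyperplane has size at most $B$ if it has an equation with integer coefficients bounded by $2^B$. The hyperplanes of the target and the coefficient vectors of the $\ell_i$ have size at most $L$, where $L\ge\log(d+1)$. Logarithms are in base two, and time counts bit operations.

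**Learning with queries.** The learner knows $s,k\ge2$, $d$, $L$, $\epsilon$ and $\delta$. It draws examples $(x,f(x))$ with $x\sim\mathcal D$, and it can obtain the exact value of $f$ at any rational point. With probability at least $1-\delta$, it must output a hypothesis $h$ with

$$\Pr_{x\sim\mathcal D}[h(x)\ne f(x)]\le\epsilon .$$

The hypothesis may have any form, but it must be evaluable without queries within the stated time bound.

The unknown distribution $\mathcal D$ is supported on points of size at most $L$ at which $f$ is continuous. For maxout networks, continuity is automatic. For trees and ensembles, it suffices that no example lies exactly on a splitting hyperplane.

## 3 State of the art of learning polyhedral functions

**Searching for boundaries.** For a single polyhedron, binary search between a positive and a negative point finds a facet, and its inequality holds for *all* positive points. With several pieces, this is no longer true. Kwek and Pitt (1998) extend their algorithm to disjoint polyhedra, in time polynomial in $1/\gamma$, where $\gamma$ is the smallest distance between two of them. The leaves of a tree touch, so their bound does not apply to trees.

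**Reducing to a Boolean problem.** One might first find the hyperplanes and then learn $f$ as a function of the sign pattern. Boolean decision trees (Bshouty, 1995) and signed sums of subcubes (Beimel et al., 2000) are learnable with queries in polynomial time. However, those algorithms query arbitrary patterns, and most patterns may correspond to no point of $\mathbb R^d$. Moreover, a splitting hyperplane is invisible to queries if the two subtrees agree along it.

Our algorithm uses only hyperplanes across which the current function is seen to change, and it never queries a pattern that is not realized by a point.

## 4 Learning a polyhedral sum

The value of a piecewise-constant function at $x$ equals its value at a base point $z$ plus the jumps met on the way from $z$ to $x$. The jump across a hyperplane $H$ is itself a piecewise-constant function on $H$, and it involves only the terms that use $H$. If few terms use $H$, we learn the jump recursively. If many do, a constant fraction of the terms vanish on one side of $H$, and we learn that side recursively. Either way the number of terms drops by a constant factor, so the recursion has logarithmic depth.

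The recursion works on *instances* $(\mathcal A,F)$. Here $\mathcal A$ is an unknown set of at most $k$ hyperplanes in $\mathbb R^{d'}$, with $d'\le d$. The function $F$ maps generic points to $\mathbb Q^{d+1}$, is constant on cells, and can be evaluated at generic rational points.

Each procedure is given a bound $B\ge\log(d+1)$ on the sizes of its points and of the hyperplanes of $\mathcal A$. We omit this argument. All proofs are in Appendix B.

### 4.1 `Learn-Sum`

For generic $x$, let $\varphi(x)=\sum_{i:\,x\in C_i}\ell_i$ be the affine function that $f$ equals near $x$. We identify it with its coefficient vector. Then $(\mathcal A,\varphi)$ is an instance, and one value of $\varphi$ costs $d+1$ queries to $f$.

**Algorithm 1** (`Learn-Sum`). The sample size $m$ is fixed in the proof of Theorem 1.

1. Set $\rho=\lfloor\log_{3/2}s\rfloor+1$ and $\kappa=\lceil\log(6m(k+2)^{2\rho+3}/\delta)\rceil$.
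2. Draw $x_1,\dots,x_m$ from $\mathcal D$, and set $v=\texttt{Perturb}(0)$.
3. Set $g=\texttt{Fit}(\varphi,\{x_1+v,\dots,x_m+v\},\rho)$.
4. Return $h$, where $h(x)$ is the affine function $g(x+v)$ evaluated at $x$.

**Theorem 1.** *Algorithm 1 learns every $(s,k)$-polyhedral sum in time*

$$k^{O(\log s)}\cdot\mathrm{poly}\big(d,L,1/\epsilon,\log(1/\delta)\big).$$

In particular, the first factor is $s^{O(\log s)}$ for oblique trees, ensembles, and maxout networks.

### 4.2 `Fit`

Fix $H\in\mathcal A$, and let $j$ be the first coordinate that appears in its equation. Let $H^+$ and $H^-$ be its open sides in the directions $\mathbf e_j$ and $-\mathbf e_j$. Deleting coordinate $j$ identifies $H$ with $\mathbb R^{d'-1}$. The other hyperplanes cut out a set $\mathcal A^H$ of hyperplanes of $H$.

At a point $y\in H$ that is generic for $\mathcal A^H$, the *jump* of $F$ is

$$J_H(y)=F(y+\eta\mathbf e_j)-F(y-\eta\mathbf e_j)\qquad\text{for small }\eta>0 .$$

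The pair $(\mathcal A^H,J_H)$ is again an instance. One value of $J_H$ costs two values of $F$.

For a region $R$, let $\mathrm{rank}(F,R)$ be the least $\sigma$ such that $F=\sum_{i=1}^\sigma c_i\mathbb 1_{C_i}$ at the generic points of $R$, for some vectors $c_i$ and regions $C_i$. The next lemma drives the recursion.

**Lemma 1.** *If $H\in\mathcal A$ meets the region $R$, then one of*

$$\mathrm{rank}(J_H,R\cap H),\qquad \mathrm{rank}(F,R\cap H^+),\qquad \mathrm{rank}(F,R\cap H^-)$$

*is at most $\frac23\,\mathrm{rank}(F,R)$.*

The learner cannot compute ranks, so it tries the three options with a reduced budget.

Given a base point $z$, let $\chi_H(x)=1$ if $z\in H^-$ and $x\in H^+$. Let $\chi_H(x)=-1$ in the reverse situation, and $\chi_H(x)=0$ otherwise. When $\chi_H(x)\ne0$, let $\pi_H(x)$ be the point where the segment $[z,x]$ meets $H$. Write $\pi_H(X)$ for the set of these points as $x$ ranges over $X$.

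**Algorithm 2** ($\texttt{Fit}(F,X,\rho)$). The input $X$ is a finite nonempty set of generic points.

1. If $\rho=0$, return the zero function if $F$ vanishes on $X$, and fail otherwise.
2. Let $\Lambda$ be the empty list.
3. Choose any $x_0\in X$. Set $z=\texttt{Perturb}(x_0)$ and $\mathcal F=\texttt{Scan}(F,X,z)$.
4. For each $H\in\mathcal F$, set $g_H=\texttt{Fit}(J_H,\pi_H(X),\rho-1)$.
5. If none of these calls failed, return the following function $g$. If $x\in S$ for some pair $(S,g_S)$ in $\Lambda$, then $g(x)=g_S(x)$ for the first such pair. Otherwise,
$$g(x)=F(z)+\sum_{H\in\mathcal F:\ \chi_H(x)\neq0}\chi_H(x)\,g_H(\pi_H(x)).$$
6. Choose $H\in\mathcal F$ whose call failed. Call $\texttt{Fit}(F,X\cap S,\rho-1)$ for $S=H^+$ and for $S=H^-$. If both calls fail, then fail.
7. Let $S$ be a side whose call returned a function $g_S$. Append $(S,g_S)$ to $\Lambda$, replace $X$ by $X\setminus S$, and go to step 3.

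The output is a tree of recursive calls. Each node stores a base point, a value, and some hyperplanes. We call a run *good* if, at every execution of step 3, all the segments $[z,x]$ with $x\in X$ are clean.

**Lemma 2.** *In a good run of $\texttt{Fit}(F,X,\rho)$, the following hold.*

1. *There are at most $2(k+2)^{2\rho}$ calls, and each executes step 3 at most $k+1$ times.*
2. *Any returned function agrees with $F$ on $X$ and has at most $(k+1)^\rho$ nodes.*
3. *If $X\subseteq R$ for a region $R$ with $\mathrm{rank}(F,R)<(3/2)^\rho$, then the call does not fail.*

### 4.3 `Scan`

Jumps along a segment can cancel, so binary search may miss some of them. It is enough to find a set of hyperplanes whose jumps account for the sample.

For a segment with endpoints of size at most $B$, its *grid* consists of the points whose parameter in $[0,1]$ is an odd multiple of $2^{-10B-3}$.

**Algorithm 3** ($\texttt{Scan}(F,X,z)$).

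1. Start with $\mathcal F=\varnothing$.
2. For each $x\in X$, cut $[z,x]$ into pieces at the hyperplanes of $\mathcal F$. Evaluate $F$ at the first and last grid points $p,q$ of each piece.
3. If $F(p)\ne F(q)$ for some piece, add $\texttt{Find-Hyperplane}(p,q)$ to $\mathcal F$ and go to step 2. Otherwise, return $\mathcal F$.

**Lemma 3.** *Suppose that $[z,x]$ is clean for all $x\in X$. Then Algorithm 3 returns a set $\mathcal F\subseteq\mathcal A$ such that*

$$F(x)=F(z)+\sum_{H\in\mathcal F:\ \chi_H(x)\neq0}\chi_H(x)\,J_H(\pi_H(x))\qquad\text{for all }x\in X .$$

*Each $H\in\mathcal F$ separates $z$ from a point of $X$ and has $J_H\not\equiv0$. The algorithm uses $\mathrm{poly}(|X|,k,d,B)$ time and evaluations, all at generic points of size $O(B)$.*

### 4.4 `Find-Hyperplane`

This procedure locates one crossing exactly, and then repeats the search on $d'$ nearby parallel segments. The method goes back to Baum (1990), Kwek and Pitt (1998), and Letchford et al. (2009). We recover the crossings as exact fractions, as in Bacchiocchi et al. (2024).

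**Lemma 4.** *Given a clean segment $[p,q]$ with $F(p)\ne F(q)$, one can find a hyperplane $H\in\mathcal A$ that separates $p$ from $q$ and has $J_H\not\equiv0$. This takes $\mathrm{poly}(d,B)$ time and evaluations, all at generic points of size $O(B)$.*

### 4.5 `Perturb`

Random points must have bounded size, so degenerate choices have positive probability. We control this by sampling from a finite grid, a technique also used by Bacchiocchi et al. (2024).

The call $\texttt{Perturb}(x)$ returns $x+2^{-3B-\kappa-1}r$, where $r$ is uniform in $\{1,\dots,2^\kappa\}^{d'}$.

**Lemma 5.** *The returned point has size $O(B+\kappa)$, and it lies on any fixed hyperplane with probability at most $2^{-\kappa}$. If $x$ is generic, the returned point lies in the cell of $x$.*

## 5 A matching lower bound

Let $t$ be an integer parameter, and set

$$N=2^t,\qquad \lambda=t^2,\qquad q=2^{2\lambda},\qquad M=N\log q .$$

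Let $\psi$ be the discrete Gaussian of width $2\sqrt N$, truncated to $[-N,N]$. We use Learning With Errors (Regev, 2009) in the following form.

**Assumption (LWE).** *Let $A\in\mathbb Z_q^{N\times2M}$, $\sigma\in\mathbb Z_q^N$ and $u\in\mathbb Z_q^{2M}$ be uniform, and let $e\sim\psi^{2M}$. No randomized algorithm running in time $2^{O(\lambda)}$ distinguishes $(A,A^\top\sigma+e)$ from $(A,u)$ with advantage $2^{-O(\lambda)}$.*

The modulus, the time, and the inverse advantage are all quasi-polynomial in the dimension $N$.

We use the pseudorandom function of Banerjee and Peikert (2014), which builds on Boneh et al. (2013). For $a\in\mathbb Z_q^N$, let $\mathrm{bin}(a)\in\{0,1\}^M$ list the binary digits of its entries. Draw public uniform matrices $A_0,A_1\in\mathbb Z_q^{N\times M}$. For binary strings, define

$$a(\varnothing)=\mathbf e_1,\qquad a(br)=A_b\,\mathrm{bin}(a(r))\quad(b\in\{0,1\}).$$

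For a uniform secret $\sigma\in\mathbb Z_q^N$ and $r\in\{0,1\}^\lambda$, let $y(r)$ be the top bit of $\langle\sigma,a(r)\rangle\bmod q$.

**Lemma 6.** *Under the assumption, no algorithm running in time $2^{O(\lambda)}$, given $A_0$ and $A_1$, distinguishes the full table $(y(r))_r$ from a uniformly random table with constant advantage.*

The main step is to place this table inside a function of size $2^{O(t)}$ so that each query reveals at most one entry. Linear inequalities can check a public computation, provided that its input is nearly Boolean. We split the $t^2$ input bits into $t$ blocks of $t$ bits. Testing one block takes a maximum of $2^t$ affine functions, and combining the $t$ tests by inclusion–exclusion takes $2^t$ terms.

**Lemma 7.** *There are $d=\mathrm{poly}(N)$, a map $E:\{0,1\}^\lambda\to\{0,1\}^d$, and functions $\beta_1,\beta_2:\mathbb R^d\to\mathbb R$, all computable in polynomial time from $A_0$ and $A_1$, with the following property. Let $r(x)\in\{0,1\}^\lambda$ be the nearest Boolean vector to the first $\lambda$ coordinates of $x$. For every $\sigma$:*

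1. *$f_1(x)=\beta_1(x)\,y(r(x))$ is an additive ensemble of oblique trees;*
2. *$f_2(x)=\beta_2(x)\,y(r(x))$ is a one-hidden-layer maxout network;*
3. *both have $s,k,L\le\mathrm{poly}(N)$, and both are continuous at $E(r)$ with value $y(r)$.*

**Theorem 2.** *Under the assumption, there is a constant $c>0$ such that neither additive ensembles of oblique trees nor one-hidden-layer maxout networks can be learned in time $n^{c\log n}$. Here $n=s+k+d+L$, $\epsilon=1/4$ and $\delta=1/3$.*

## Appendix

Appendix A discusses related works. Appendix B contains the proofs, and Appendix C contains a lemma on sizes. Appendix D gives a faster bound when each term has few constraints.

## A Related Works

**Functions of halfspaces.** From random examples alone, Alman, Patel and Servedio (2026) learn any function of $k$ halfspaces in time $2^{\sqrt d(\log d)^{O(k)}}$. Lu (2026) obtains $2^{O(\sqrt d)}$ for an intersection of two. With Boolean queries, Gopalan, Klivans and Meka (2012) learn functions of $k$ halfspaces under product distributions, in time exponential in $k$. These learners have weaker access than ours, since we query arbitrary rational points.

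**Recursive algorithms.** Trying recursive calls with a reduced budget comes from Ehrenfeucht and Haussler (1989). The split between frequent and rare hyperplanes in Lemma 1 is analogous to the split on variables of Fredman and Khachiyan (1996). The new step is to recurse on the jump function when a hyperplane is rare.

**Hardness.** Making queries uninformative through a public validity check is due to Angluin and Kharitonov (1995). Klivans and Sherstov (2009) derive hardness for intersections of halfspaces from lattice problems, without queries. Chen et al. (2022) prove lower bounds with queries for constant-depth ReLU networks. Checking a circuit by linear inequalities is standard (Dobkin et al., 1979).

## B Omitted Proofs

### B.1 Proofs for Section 4

**Proof of Lemma 1.** Take a representation $F=\sum_{i=1}^\sigma c_i\mathbb 1_{C_i}$ on $R$ with $\sigma=\mathrm{rank}(F,R)$. Each $C_i$ is nonempty, so any description of it uses at most one side of $H$. Fix such descriptions. Let $\sigma_+$ and $\sigma_-$ count those that use $H^+$ and $H^-$, respectively.

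A term that uses neither side contributes nothing to $J_H$. A term that uses $H^\pm$ contributes $\pm c_i\mathbb 1_{C_i'}$, where $C_i'$ is the intersection of $H$ with its other constraints. This set is a region for $\mathcal A^H$ or is empty. The set $R\cap H$ is also a region for $\mathcal A^H$. Hence

$$\mathrm{rank}(J_H,R\cap H)\le\sigma_++\sigma_-.$$

Terms that use $H^\mp$ vanish on $H^\pm$, so $\mathrm{rank}(F,R\cap H^\pm)\le\sigma-\sigma_\mp$. If $\sigma_++\sigma_->2\sigma/3$, then one of $\sigma_+,\sigma_-$ exceeds $\sigma/3$, which gives the claim. ∎

**Proof of Lemma 2.** By Lemma 5, $z$ lies in the cell of $x_0$. By Lemma 3, every $H\in\mathcal F$ therefore separates two points of the current set $X$. So all recursive calls receive nonempty sets. The points of $\pi_H(X)$ are generic for $\mathcal A^H$ because the segments are clean.

*Item 1.* After step 7, the remaining points lie on one side of $H$. Thus $H$ never enters $\mathcal F$ again in this call. Step 7 runs at most $k$ times, and step 3 at most $k+1$ times. Each round makes at most $k+2$ recursive calls. The recursion therefore has branching at most $(k+2)^2$ and depth at most $\rho$.

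*Item 2.* We use induction on $\rho$; the case $\rho=0$ is immediate. A point removed with the pair $(S,g_S)$ lies in $S$ and in no earlier side of $\Lambda$, so it receives the value $g_S(x)=F(x)$. A point that is never removed receives the value $F(x)$ by Lemma 3 and the induction hypothesis for the $g_H$.

The hyperplanes of $\Lambda$ and those of the final set $\mathcal F$ are all distinct. So each node has at most $k$ children, and there are at most $(k+1)^\rho$ nodes.

*Item 3.* We again use induction. If $\rho=0$, the rank is zero and $F$ vanishes on $X$.

Let $\rho\ge1$. Throughout the call, $X\subseteq R$. Also $z\in R$, because a region that contains a generic point contains its cell. By convexity, each $H\in\mathcal F$ meets $R$, and $\pi_H(X)\subseteq R\cap H$.

Suppose that the call for $H$ in step 4 fails. By induction,

$$\mathrm{rank}(J_H,R\cap H)\ge(3/2)^{\rho-1}>\tfrac23\,\mathrm{rank}(F,R).$$

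Lemma 1 then gives a side $S$ of $H$ with $\mathrm{rank}(F,R\cap S)<(3/2)^{\rho-1}$. By induction, the call for $S$ succeeds. So step 6 never fails. ∎

The next two proofs use the following facts about the grid of a clean segment. By Lemma 8(ii), crossings occur at parameters with denominator at most $D=2^{5B}$. These parameters are at least $1/D^2$ apart, and at least $1/D$ from $0$ and $1$. Grid parameters have reduced denominator $8D^2$ and spacing $1/(4D^2)$. Consequently:

- all grid points are generic;
- there is at most one crossing between consecutive grid points, and there is a grid point between any two crossings;
- the first and last grid points lie in the cells of the two endpoints.

**Proof of Lemma 3.** Each call to `Find-Hyperplane` is made on a clean subsegment that meets no hyperplane of $\mathcal F$. By Lemma 4, it returns a new member of $\mathcal A$ that has a nonzero jump and separates $z$ from a point of $X$. So there are at most $k$ such calls, which gives the cost bound.

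At termination, $F$ has equal values at the first and last grid points of every piece. Two consecutive pieces of $[z,x]$ meet at a point $\pi_H(x)$ with $H\in\mathcal F$. The two grid points adjacent to $\pi_H(x)$ enclose no other crossing, so $F$ changes by $\chi_H(x)J_H(\pi_H(x))$ between them. Summing along the segment gives the identity. ∎

**Proof of Lemma 4.** Binary search on the grid finds consecutive grid points at which $F$ differs. Exactly one crossing lies between them. Its parameter is the only fraction in that interval with denominator at most $D$, and continued fractions recover it in polynomial time (Schrijver, 1986, Chapter 6).

We obtain a point $y$ of size $O(B)$ that lies on exactly one hyperplane $H\in\mathcal A$, with $J_H(y)\ne0$. It remains to compute $H$.

By Lemma 8(i), a cube around $y$ of radius $2^{-O(B)}$ meets no other hyperplane. In this cube, $F$ takes one value on each side of $H$, and the two values differ.

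Put $u=q-p$. Choose $\tau=2^{-O(B)}$ so that the points $y\pm\tau u$ lie in the concentric cube of half the radius. These points lie on opposite sides of $H$, at distance at least $2^{-O(B)}$ from it. So for a suitable $\eta=2^{-O(B)}$ and every $j$, the points $y+\eta\mathbf e_j\pm\tau u$ also lie in the cube and on opposite sides of $H$.

Apply the same search to these $d'$ clean segments. It gives numbers $t_j$ with $y+\eta\mathbf e_j+t_ju\in H$. Write $H=\{x:w\cdot(x-y)=0\}$, normalized so that $w\cdot u=1$. Then $w_j=-t_j/\eta$, which determines $H$. Reducing its equation to coprime integers gives coefficients bounded by $2^B$. ∎

**Proof of Lemma 5.** The size bound is immediate. The displacement is less than $2^{-3B}$ in each coordinate, so the claim on the cell follows from Lemma 8(i).

Given a hyperplane, choose a coordinate that appears in its equation and fix all the other entries of $r$. At most one of the $2^\kappa$ values of the remaining entry puts the point on the hyperplane. ∎

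**Proof of Theorem 1.** *The run is good.* The point $x_i+v$ lies on a given hyperplane with probability at most $2^{-\kappa}$. So all these points are generic, except with probability $mk2^{-\kappa}$.

Consider an execution of step 3 of `Fit`, with all earlier choices fixed and good. Suppose that $[z,x]$ meets $H\cap H'$ for distinct hyperplanes $H,H'$ of the current instance. Then $z$ lies in the affine hull of $\{x\}\cup(H\cap H')$. This hull is a hyperplane that does not depend on $z$. So this execution produces a segment that is not clean with probability at most $mk^22^{-\kappa}$.

By Lemma 2(1), the total failure probability is at most $3m(k+2)^{2\rho+3}2^{-\kappa}\le\delta/2$. We stop any run that exceeds the time bound derived below.

*Consistency.* We have $\mathrm{rank}(\varphi,\mathbb R^d)\le s<(3/2)^\rho$. By Lemma 2, `Fit` returns $g$ with $g(x_i+v)=\varphi(x_i+v)$ for all $i$.

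By Lemma 8(i), the shift $v$ crosses no hyperplane that misses $x_i$. Hence $x_i$ lies in the closure of the cell of $x_i+v$. Since $f$ is continuous at $x_i$, we get $h(x_i)=f(x_i)$.

*Sizes.* The initial points and hyperplanes have size $B_0=O(L+\kappa)$. By Lemmas 5 and 8(iii), sizes grow by at most a constant factor at each level of the recursion. They stay below $2^{O(\rho)}B_0=\mathrm{poly}(s)B_0$.

To evaluate a jump, we lift the point to $H$ and move it off $H$ by an amount $\eta$ given by Lemma 8(i). This multiplies its size by a constant. To evaluate $\varphi$, we query the point and $d$ nearby points of its cell. So any evaluation in the recursion costs at most $2^\rho(d+1)$ queries to $f$, at points of size $\mathrm{poly}(s)B_0$. Every value is a signed sum of at most $2^\rho s$ of the $\ell_i$, and thus has size $\mathrm{poly}(s,L)$.

*Generalization.* By Lemma 2(2), $h$ has a description of at most

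$$K=(k+1)^\rho\,\mathrm{poly}(s,d,L,\kappa)$$

bits. The probability that some hypothesis of this length is consistent with the sample and has error above $\epsilon$ is at most $2^{K+1}(1-\epsilon)^m$. This is at most $\delta/2$ when $m\ge(K+\log(4/\delta))/\epsilon$.

Since $\kappa$ is logarithmic in $m$, this inequality holds for some $m=k^{O(\log s)}\mathrm{poly}(d,L,1/\epsilon,\log(1/\delta))$. Lemmas 2(1) and 3 then give the running time. Evaluating $h$ visits each node at most once. ∎

### B.2 Proofs for Section 5

**Proof of Lemma 6.** We include the hybrid argument for our parameters. For $0\le j\le\lambda$, define a table over $\mathbb Z_q$ by

$$Y_j(r)=\langle\sigma_{r_{\le j}},a(r_{>j})\rangle+\sum_{i=1}^\lambda\langle v_{r_{\le i}},\mathrm{bin}(a(r_{>i}))\rangle .$$

All the vectors $\sigma_w,v_w$ are independent. Each $\sigma_w$ is uniform in $\mathbb Z_q^N$. The vector $v_w$ is uniform in $\mathbb Z_q^M$ if $|w|\le j$, and it is drawn from $\psi^M$ otherwise.

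For $r=wbr'$ with $|w|=j$, the terms of $Y_j(r)$ that contain $\sigma_w$ and $v_{wb}$ add up to

$$\langle A_b^\top\sigma_w+v_{wb},\ \mathrm{bin}(a(r'))\rangle .$$

The pair $(A_b^\top\sigma_w+v_{wb})_{b=0,1}$ is an LWE sample for the matrix $[A_0\,|\,A_1]$. Replace it by a uniform pair.

Let $G$ be the matrix with $G\,\mathrm{bin}(a)=a$ for all $a$. A uniform vector is distributed as $G^\top\sigma_{wb}+v_{wb}$ with both $\sigma_{wb}$ and $v_{wb}$ uniform. So making this replacement for every $w$ of length $j$ turns $Y_j$ into $Y_{j+1}$.

There are $2^\lambda-1$ replacements in all, and each hybrid can be sampled in time $2^{O(\lambda)}$. Embedding the LWE challenge at a random replacement shows that $Y_0$ and $Y_\lambda$ cannot be distinguished with constant advantage in time $2^{O(\lambda)}$.

The table $Y_\lambda$ is uniform, since $a(\varnothing)=\mathbf e_1$. The entry $Y_0(r)$ differs from $\langle\sigma_\varnothing,a(r)\rangle$ by at most $\Delta=\lambda MN$.

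Suppose that a test accepts $y$ more often than a random table, by a constant. Given a table over $\mathbb Z_q$, accept if some entry is within $\Delta$ of $0$ or $q/2$ modulo $q$. Otherwise, run the test on the top bits. On $Y_0$, this accepts at least as often as the test accepts $y$. On $Y_\lambda$, the first rule adds at most $2^\lambda(4\Delta+2)/q=o(1)$ to the acceptance probability. This is a contradiction. ∎

**Proof of Lemma 7.** *The label depends on one linear form.* Let $\sigma_{ij}$ be the $j$-th binary digit of $\sigma_i$, and let $\alpha_{ij}(r)=2^ja_i(r)\bmod q$. The integer

$$W(r)=\sum_{i,j}\sigma_{ij}\,\alpha_{ij}(r)$$

lies in $[0,Mq)$ and is congruent to $\langle\sigma,a(r)\rangle$ modulo $q$. Thus $y(r)=1$ exactly when $W(r)$ lies in one of the disjoint windows

$$I_z=[zq+q/2,\ (z+1)q-1],\qquad 0\le z<M .$$

Take a NAND circuit with $d=\mathrm{poly}(N)$ wires that computes all the bits of all the $\alpha_{ij}(r)$. Its first $\lambda$ wires are the inputs. Let $E(r)$ list the values of all wires. The circuit does not depend on $\sigma$. We have $W(r)=\widetilde W(E(r))$ for a linear form $\widetilde W$ whose coefficients are nonnegative integers with sum at most $Mq$.

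*The public test.* Let $V(x)$ be the maximum of $0$ and the following affine functions:

- $-x_i$ and $x_i-1$, for every wire $i$;
- $1-x_i-x_l$, $\;1-x_j-x_l$ and $x_i+x_j+x_l-2$, for every gate $l=\mathrm{NAND}(i,j)$.

Put $\eta=3^{-d}/(4tMq)$. Index the inputs as $x_{b,i}$ with $b,i\in[t]$, and define

$$g_b(x)=\max_{v\in\{0,1\}^t}\Big(\eta-\sum_{i:\,v_i=0}x_{b,i}-\sum_{i:\,v_i=1}(1-x_{b,i})\Big),$$

$$\Omega=\{x:\ V(x)<\eta\text{ and }g_b(x)>0\text{ for all }b\}.$$

We have $V(E(r))=0$ and $g_b(E(r))=\eta$. So the open set $\Omega$ contains every $E(r)$.

Conversely, let $x\in\Omega$. For the maximizing $v$ in $g_b$, the $t$ subtracted quantities each exceed $-\eta$, and their sum is below $\eta$. Hence each input is within $t\eta$ of the corresponding bit of $r(x)$.

If both inputs of a gate are within $\theta\ge\eta$ of their correct values, the constraints put its output within $2\theta+\eta\le3\theta$ of its correct value. By induction along the circuit,

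$$\|x-E(r(x))\|_\infty\le3^dt\eta=\frac1{4Mq}.$$

Therefore $|\widetilde W(x)-W(r(x))|\le1/4$. Define

$$S_z(x)=\max\Big\{zq+\tfrac q2-\tfrac12-\widetilde W(x),\ \ \widetilde W(x)-(z+1)q+\tfrac12\Big\}.$$

For $x\in\Omega$, we have $S_z(x)\le-1/4$ if $W(r(x))\in I_z$, and $S_z(x)\ge1/4$ otherwise.

*The ensemble.* Let $\beta_1=\mathbb 1_\Omega$. Expanding $\prod_b(1-\mathbb 1[g_b\le0])$ gives

$$f_1=\sum_{z=0}^{M-1}\ \sum_{T\subseteq[t]}(-1)^{|T|}\,\mathbb 1\big[V<\eta,\ S_z<0,\ g_b\le0\text{ for all }b\in T\big].$$

Each of these $MN$ terms is a signed indicator of an intersection of $\mathrm{poly}(N)$ halfspaces. It is computed by a tree that tests those halfspaces one after another. Moreover, $f_1$ is constant and equal to $y(r)$ near $E(r)$.

*The maxout network.* Let $U=(t+1)V$ and $U_z=\max\{U,S_z\}$, and define

$$\beta_2=\eta^{-1}\max\{0,\ \min_bg_b-U\}.$$

Everywhere, $g_b\le\eta+tV$, and so $\min_bg_b-U\le\eta-V$. Hence $\beta_2$ vanishes outside $\Omega$. Also $\beta_2(E(r))=1$. We claim that

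$$f_2=\eta^{-1}\sum_{z=0}^{M-1}\max\{0,\ \min_bg_b-U_z\}.$$

Outside $\Omega$, every summand vanishes, because $U_z\ge U$. Inside $\Omega$, there are two cases. If $W(r(x))\in I_z$, then $U_z=U$. Otherwise $U_z\ge1/4>(t+1)\eta\ge g_b$, and the summand vanishes. This proves the claim.

Finally, the identity $\min_b p_b=\sum_{\varnothing\ne T\subseteq[t]}(-1)^{|T|+1}\max_{b\in T}p_b$, applied to $p_b=\max\{g_b,U_z\}$, gives

$$\max\{0,\ \min_bg_b-U_z\}=-U_z+\sum_{\varnothing\ne T\subseteq[t]}(-1)^{|T|+1}\max\Big\{U_z,\ \max_{b\in T}g_b\Big\}.$$

So $f_2$ is a linear combination of $MN$ maxima, each of $\mathrm{poly}(N)$ affine functions. In both constructions, all coefficients have size $\mathrm{poly}(N)$. ∎

**Proof of Theorem 2.** Fix $i\in\{1,2\}$. Let $\mathcal D$ be the distribution of $E(r)$ for uniform $r$. By Lemma 7, the target $f_i$ has $n\le N^C$ for a constant $C$. Put $c=1/(2C^2)$, so that $n^{c\log n}\le2^{\lambda/2}$, and suppose that a learner runs within this time.

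Given $A_0$, $A_1$ and a table $y'$, run the learner for at most $2^{\lambda/2}$ steps. Supply examples $(E(r),y'(r))$, and answer a query $x$ by $\beta_i(x)\,y'(r(x))$. Accept if the output satisfies $h(E(r))=y'(r)$ for at least three quarters of all $r$. The whole test takes time $2^{O(\lambda)}$.

If $y'=y$, the simulation is exact, so the test accepts with probability at least $2/3$. If $y'$ is uniform, the simulation reads at most $2^{\lambda/2}$ entries before $h$ is fixed. The other entries are independent of $h$, so the test accepts with probability $o(1)$ by Hoeffding's inequality. This contradicts Lemma 6. ∎

## C Additional Technical Lemmas

**Lemma 8.** *Let $B\ge\log(d+1)$ and $d'\le d$. Let the points $p,q$ and the hyperplanes $H,H'$ in $\mathbb R^{d'}$ have size at most $B$.*

*(i) If $p\notin H$, the $\ell_\infty$ distance from $p$ to $H$ is at least $2^{-3B}$.*

*(ii) If $H$ separates $p$ from $q$, it crosses $[p,q]$ at a parameter with denominator at most $2^{5B}$.*

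*(iii) This crossing point has size $O(B)$. So do $H\cap H'$ as a hyperplane of $H$, and the lift to $H$ of any point of size at most $B$.*

**Proof.** Let $\omega(x)=w\cdot x+w_0$ be the integer equation of $H$. Then $\omega(p)=a/b$ for integers with $|a|\le2^{3B}$ and $1\le b\le2^B$. Also $\|w\|_1\le2^{2B}$. The distance in (i) is $|\omega(p)|/\|w\|_1\ge2^{-3B}$.

If $\omega(q)=a'/b'$, the crossing parameter is $ab'/(ab'-a'b)$. This gives (ii) and the size of the crossing point.

If coordinate $j$ is deleted and $\omega'$ is the equation of $H'$, then $H\cap H'$ has equation $w_j\omega'-w'_j\omega$. Lifting a point solves $\omega(x)=0$ for $x_j$. Both operations give size $O(B)$. ∎

## D Extension to Terms with Few Constraints

**Theorem 3.** *If each region $C_i$ is an intersection of at most $r\ge2$ halfspaces, then $f$ can be learned in time $r^{O(r)}\,\mathrm{poly}(s,d,L,1/\epsilon,\log(1/\delta))$.*

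**Proof.** We may take $k\le sr$. Run Algorithm 1 with $\rho=r+1$.

By the computation in the proof of Lemma 1, a jump keeps only the terms that use its hyperplane, and removes at least one constraint from each. After $r$ jumps, the function is constant and `Scan` returns no hyperplane. So no call fails, and steps 6 and 7 of `Fit` are never reached.

By Lemma 3, every call at depth $j\ge1$ has a nonzero function, so some term survives all $j$ jumps. The call is then determined by that term and an ordered list of $j$ of its constraints. Hence there are at most

$$\sum_{j=0}^r s\,\frac{r!}{(r-j)!}\le3s\cdot r!$$

calls, and at most as many nodes in the hypothesis. Sizes and evaluation costs grow by a factor $2^{O(r)}$. The rest of the proof of Theorem 1 applies unchanged. ∎

Theorem 3 gives polynomial time for maxout networks with a bounded number of affine functions per unit. For trees and ensembles of depth $O(\log s)$, it replaces the factor $s^{O(\log s)}$ by $s^{O(\log\log s)}$.
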